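\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title[Bulk expansions for $\beta$-ensembles]{Complete bulk expansions for the density and correlations of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta>0$ and every regular one-cut analytic weight, we obtain the complete large $N$ expansion of the eigenvalue density at a fixed point of the bulk. Besides the smooth series in $1/N$, it contains an oscillatory series of relative order $N^{-2n^2/\beta}$ for each harmonic $n$ of the mean spacing. We compute the leading amplitude and phase of every harmonic. This extends to all $\beta$, and to all orders, a formula found by Desrosiers and Forrester for classical weights and even $\beta$. The local $k$-point correlations have an expansion of the same form, whose coefficients are differential operators applied to a universal sequence of distributions. In particular, bulk universality at fixed energy holds with the sharp rate $N^{-\min(1,2/\beta)}$. The main tools are two linear differential equations, one for the Jacobi weight and one for the Gaussian weight. The results are made explicit for the Cauchy ensemble.
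\end{abstract}
\maketitle

\section{Introduction}\label{S1}
Wigner's semicircle law \cite{Wi55} describes the eigenvalue density of a large random matrix to leading order. At finite $N$ the density also has ripples on the scale of the mean spacing. For the GUE with weight $e^{-Nx^2/2}$, Hermite polynomial asymptotics give \cite{GFF05}
\begin{equation}\label{1.1}
\rho_{(1)}(x)=N\rho(x)-\frac{\cos 2\pi Nu(x)}{\pi(4-x^2)}+O\Big(\frac1N\Big),\qquad |x|<2,
\end{equation}
where $\rho(x)=\sqrt{4-x^2}/2\pi$ and $u$ is its distribution function. Our subject is the analogue of \eqref{1.1}, to all orders, for the eigenvalue probability density function (PDF) proportional to
\begin{equation}\label{1.2}
\prod_{l=1}^Nw(x_l)\prod_{1\le j<l\le N}|x_l-x_j|^\beta,\qquad\beta>0.
\end{equation}

The smoothed problem is well understood. Johansson \cite{Jo98} found the first correction to the mean of a linear statistic, and Borot and Guionnet \cite{BG13} proved the full $1/N$ expansion. Explicit terms are given in \cite{WF14} for the Gaussian weight. For the Cauchy weight with $\beta=1,2,4$, Forrester and Rahman \cite{FR21} computed them from linear differential equations for the density. Smoothing removes the oscillations, however, and these can be larger than every smooth correction.

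Pointwise results have relied on exact formulas. For Gaussian and Laguerre weights, the cases $\beta=1,4$ are treated in \cite{FFG06}. Desrosiers and Forrester \cite{DF06} treated even $\beta$, for which the density is a $\beta$-dimensional integral. They found harmonics of relative order $N^{-2n^2/\beta}$, as Haldane's theory of one-dimensional fluids \cite{Ha81} predicts for all $\beta$. The corresponding prediction for the pair correlation of the limiting ${\rm Sine}_\beta$ process is studied in \cite{QV25,DM26}, and Assiotis \cite{As26} has established its leading term. For general potentials, convergence of the local statistics is known in various forms \cite{BEY14,Sh14,BFG15,LSY19}, without identification of the corrections. Bulk corrections have been studied for the circular ensemble \cite{FS25}, where rotation invariance rules out a term such as the cosine in \eqref{1.1}. For general $\beta$ we know of no earlier pointwise expansion of the density, even for the Gaussian weight.

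To state our results, put $\kappa=\beta/2$. We call a weight $w=e^{-\kappa NV-W}$ \emph{regular one-cut} if the following hold.
\begin{itemize}
\item[(i)] $V$ and $W$ are independent of $N$, and are real analytic near an interval $[x_-,x_+]$.
\item[(ii)] With $R(x)=\sqrt{(x_+-x)(x-x_-)}$, there is a probability density $\rho$ on this interval such that $\rho/R$ is analytic and positive on $[x_-,x_+]$, and $V'(x)=2\,{\rm PV}\!\int\rho(y)(x-y)^{-1}dy$ on $(x_-,x_+)$.
\item[(iii)] For each $\delta>0$, the probability that some eigenvalue is at distance more than $\delta$ from $[x_-,x_+]$ is exponentially small in $N$.
\end{itemize}
Condition (iii) follows from the usual confinement assumptions on the effective potential \cite{BG13}. The class contains the Gaussian weight, and the Laguerre, Jacobi and Cauchy weights with parameters proportional to $N$ and two soft edges. Define
\begin{equation}\label{1.3}
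\gamma_x(\phi)=\frac{R(x)}{2\pi^2\kappa}\int_{x_-}^{x_+}\frac{\phi[x,y]}{R(y)}\,dy,\qquad \phi[x,y]=\frac{\phi(x)-\phi(y)}{x-y},
\end{equation}
and, with $d(x)=4R(x)^2/(x_+-x_-)$,
\begin{equation}\label{1.4}
u(x)=\int_{-\infty}^x\rho(y)\,dy,\qquad v(x)=\gamma_x\big(W+(1-\kappa)\log\rho\big),\qquad L(x)=2\pi N\rho(x)d(x).
\end{equation}

\begin{theorem}\label{T1}
Let $\beta>0$ and let $w$ be regular one-cut. There are smooth functions $a_{n,j}$ such that, for every $m>0$ and uniformly on compact subsets of $(x_-,x_+)$,
\begin{equation}\label{1.5}
\frac{\rho_{(1)}(x)}{N\rho(x)}=\sum_{\substack{n\in\mathbb Z,\ j\ge0\\ j+2n^2/\beta<m}}\frac{e^{2\pi in(Nu(x)+v(x))}}{L(x)^{2n^2/\beta}}\,\frac{a_{n,j}(x)}{N^j}+O(N^{-m}).
\end{equation}
Moreover $a_{0,1}=v'/\rho$, and the leading coefficients are the constants
\begin{equation}\label{1.6}
a_{n,0}=(-1)^n\prod_{l=1}^{|n|}\frac{\Gamma(1+2l/\beta)}{\Gamma(1-2(l-1)/\beta)}.
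\end{equation}
If $a_{n,0}=0$ then $a_{n,j}=0$ for all $j$.
\end{theorem}

Thus all harmonics are present when $\beta$ is irrational. When $\beta/2=p/q$ in lowest terms, exactly those with $|n|\le p$ are present. The same structure governs the local correlations.

\begin{theorem}\label{T2}
For $\beta>0$ and $k\ge1$ there are distributions $\Lambda_n$ on $\mathbb R^k$, $n\in\mathbb Z$, with the following property. For every regular one-cut weight, every $g\in C_c^\infty(\mathbb R^k)$ and every $m>0$,
\begin{multline}\label{1.7}
\Big\langle\sum_{j_1,\dots,j_k\ {\rm distinct}}g\big(N(u(x_{j_1})-u(x)),\dots,N(u(x_{j_k})-u(x))\big)\Big\rangle\\
=\sum_{\substack{n\in\mathbb Z,\ j\ge0\\ j+2n^2/\beta<m}}\frac{e^{2\pi in(Nu(x)+v(x))}}{L(x)^{2n^2/\beta}}\,\frac{\Lambda_n[D_jg]}{N^j}+O(N^{-m}),
\end{multline}
uniformly on compact subsets of $(x_-,x_+)$. Here $D_0=1$, and the $D_j$ are differential operators with polynomial coefficients. They depend on the weight and smoothly on $x$, but not on $n$, $N$ or $g$. The distribution $\Lambda_0$ is the $k$-point correlation measure of ${\rm Sine}_\beta$ with unit density.
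\end{theorem}

The error in bulk universality at a fixed energy is therefore $O(N^{-\min(1,2/\beta)})$. Already for $k=1$ this cannot be improved, since $a_{1,0}\neq0$ and since $v'\ne0$ for the Gaussian weight with $\beta\ne2$. For $\beta>2$ the leading correction is oscillatory and has a universal form.

The proof first treats test functions of bounded frequency. In Section \ref{S2} we relate any two regular one-cut ensembles of the same size, to all orders. In Section \ref{S3} a differential equation for the Jacobi weight allows one eigenvalue to be removed from either end of the spectrum. This gives recurrences in $N$. Comparing the two ends shows that their solution is periodic in the counting variable $Nu$, which produces the harmonics. In Section \ref{S4} a differential equation for the Gaussian weight relates consecutive harmonics, and so determines the exponents and amplitudes. In Section \ref{S5} we bound the high frequencies, complete the proofs, and specialise to the Cauchy weight.

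\section{Relating the correlations for different weights}\label{S2}
\subsection{Test functions}
Fix $k\ge1$ and $K>0$, and put $\partial=\sum_{i=1}^k\partial/\partial s_i$. In the coordinates $s_1,s_2-s_1,\dots,s_k-s_1$ this is the derivative in $s_1$. We write $\nu=i\partial/2\pi$ for the dual Fourier variable. Let $\cS$ be the space of Schwartz functions on $\mathbb R^k$ which vanish unless all $|s_i-s_1|\le K$, and whose Fourier support lies in $|\nu|\le K$.

Let $\cA$ be the real algebra generated by $1$ and the operators $\ell_p=\sum_is_i^p\,\partial/\partial s_i$, $p\ge0$. Elements of $\cA$, and smooth functions of $\nu$, act continuously on $\cS$. Commutation with a polynomial $M(\partial)$ lowers the degree in $s$. Hence for $D\in\cA$ the conjugate $e^{-M(\partial)}De^{M(\partial)}$ lies in $\cA$, and it is a polynomial in the coefficients of $M$.

For real $c\in(0,N)$ set $E=u^{-1}(c/N)$ and $s_j=Nu(x_j)-c$. Define
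\[
\Phi_c[g]=\av f,\qquad f=\sum_{j_1,\dots,j_k\ {\rm distinct}}g(s_{j_1},\dots,s_{j_k}).
\]
Then
\begin{equation}\label{2.1}
\Phi_c=\Phi_{c+t}\circ e^{t\partial},\qquad|\Phi_c[g]|\le N^k\sup|g|.
\end{equation}
Throughout, $c/N$ stays in a compact subset of $(0,1)$ and estimates are uniform in $c$. An error $O(N^{-m})$ which is linear in $g\in\cS$ is bounded by $N^{-m}$ times a seminorm of $g$. For a formal series $T$ of operators, $\Phi\doteq\Phi'\circ T$ means that for each $m$ we have $\Phi[g]=\Phi'[Tg]+O(N^{-m})$ once $T$ is truncated at a sufficiently high order. Since $m$ is arbitrary, a fixed power of $N$ such as the one in \eqref{2.1} is harmless.

As $g$ decays rapidly, we may insert in $f$ a smooth cutoff which confines the $x_{j_i}$ to a small neighbourhood of $E$. We do so whenever $f$ is differentiated. For smooth $\xi$ write $\xi\cdot\nabla=\sum_j\xi(x_j)\,\partial/\partial x_j$. By Taylor's theorem, $N^{-1}\xi\cdot\nabla$ acts on $g$ as a series
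\begin{equation}\label{2.2}
(\xi\rho)(E)\,\partial+\sum_{p\ge1}N^{-p}c_p(E)\,\ell_p .
\end{equation}

We call a series \emph{admissible} if it has the form
\begin{equation}\label{2.3}
T=e^{M(\partial)}\Big(1+\sum_{j\ge1}N^{-j}D_j\Big),\qquad M(\partial)=M_1\partial+M_2\partial^2,
\end{equation}
where $M_1,M_2\in\mathbb R$ and $D_j\in\cA$ depend smoothly on $c/N$ and on any other macroscopic parameters. Products and inverses of admissible series are admissible. The letter $\mu$ will also denote real linear combinations of $\partial$ and $\partial^2$.

\begin{proposition}\label{P2.1}
Let $\Phi^\theta$ be functionals satisfying the bound in \eqref{2.1}. Let $C(\theta)=\mu_\theta+\sum_{j\ge1}N^{-j}C_j(\theta)$, with $C_j\in\cA$, be smooth in $\theta\in[0,1]$. Suppose that either
\[
\partial_\theta\Phi^\theta\doteq\Phi^\theta\circ C(\theta),\qquad\text{or}\qquad\Phi^{\theta+1/N}\doteq\Phi^\theta\circ(1+N^{-1}C(\theta))\quad\text{for }N\theta=0,\dots,N-1 .
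\]
Then $\Phi^1\doteq\Phi^0\circ T$, where $T$ is admissible with $M=\int_0^1\mu_\theta\,d\theta$.
\end{proposition}

\begin{proof}
Seek an admissible $T(\theta)$ with $T(1)=1$ such that $T'=-CT$, or respectively $T(\theta)=(1+N^{-1}C(\theta))T(\theta+1/N)$. The leading order gives $M(\theta)=\int_\theta^1\mu$. After multiplication by $e^{-M(\theta)}$, each further order expresses $D_j'$ as an element of $\cA$ determined by the earlier terms. So $T(\theta)$ exists. The derivative, or increment, of $\Phi^\theta[T(\theta)g]$ is then $O(N^{-m})$. Integrate or sum over $\theta$.
\end{proof}

\subsection{The loop equation}
When there are no boundary terms, integration by parts in \eqref{1.2} gives
\begin{equation}\label{2.4}
\av{\xi\cdot\nabla F}+\av{F\,\delta(\xi)}=0,\qquad
\delta(\xi)=\kappa\sum_{i,j=1}^N\xi[x_i,x_j]+\sum_{j=1}^N\Big((1-\kappa)\xi'+\frac{w'}{w}\xi\Big)(x_j).
\end{equation}
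Let $I$ be a compact interval slightly larger than $[x_-,x_+]$. For $\phi\in C^\infty(I)$ put $\xi_\phi(x)=-\kappa\gamma_x(\phi)/\rho(x)$, which extends smoothly to $I$. This function solves
\begin{equation}\label{2.5}
2\int\xi[x,y]\rho(y)\,dy-V'(x)\xi(x)=\phi(x)+{\rm const},\qquad x\in I.
\end{equation}
Indeed, for a Chebyshev polynomial $\phi$ this is the classical formula for the finite Hilbert transform, continued analytically to $I$, and polynomials are dense in $C^\infty(I)$. If $V$ depends on a parameter $\theta$, then differentiating condition (ii) and comparing with \eqref{2.5} gives the linear response formula
\begin{equation}\label{2.6}
\partial_\theta u(x)=\kappa\gamma_x(\partial_\theta V).
\end{equation}
We will also use the evaluation
\begin{equation}\label{2.7}
\gamma_x\Big(\frac1{z-\cdot}\Big)=\frac{R(x)}{2\pi\kappa(z-x)\sqrt{(z-x_-)(z-x_+)}} .
\end{equation}

\subsection{Changing the weight}
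Comparison of two weights by transport of the equilibrium measure is the method of \cite{Sh14,BFG15}, and iteration of the loop equation is the method of \cite{BG13}. The next result combines the two.

\begin{proposition}\label{P2.2}
For any two regular one-cut weights, $\Phi^1_c\doteq\Phi_c^0\circ T$ with $T$ admissible and
\begin{equation}\label{2.8}
M_1=-\big[v(E)\big]_0^1,\qquad M_2=\frac1{4\pi^2\kappa}\big[\log(\rho d)(E)\big]_0^1 .
\end{equation}
The brackets denote the difference between the values for the two weights.
\end{proposition}

\begin{proof}
Both $v$ and $\rho d$ are affine invariant, so we may assume that the supports agree. By (iii) we may restrict both ensembles to $I$. Interpolate $V$ and $W$ linearly in $\theta\in[0,1]$; then $\rho$ and $u$ are also linear in $\theta$. Put $X=\sum_j\delta_{x_j}-N\rho\,dx$, and let $\|X\|$ be the supremum of $X(\phi)$ over $1$-Lipschitz $\phi$. We use two known estimates, uniform in $\theta$. The first is that (iii) holds for the interpolating ensembles \cite[Prop.~2.1]{BG13}. The second is the concentration inequality \cite{MM14}, \cite[\S3]{BG24},
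\begin{equation}\label{2.9}
{\rm Prob}(\|X\|>N\epsilon)\le\exp\big(CN\log N-N^2\epsilon^2/C\big).
\end{equation}

By a polynomial in $X$ we mean a finite sum of integrals of smooth kernels against tensor powers of $X$. By \eqref{2.9}, one of degree $p$ has mean absolute value $O((N\log N)^{p/2})$. Let $\Theta$ be such a polynomial, and apply \eqref{2.4} with $F=f\Theta$ and $\xi=\xi_\phi$. Cutting $\xi$ off near the ends of $I$ costs an exponentially small error. Up to this error, \eqref{2.5} and (ii) give
\begin{equation}\label{2.10}
\av{f\Theta X(\phi)}=\mathfrak m(\phi)\av{f\Theta}-\frac1{\kappa N}\av{\Theta\,\xi\cdot\nabla f+f\,\xi\cdot\nabla\Theta}-\frac1N\av{f\Theta\,\Omega_\xi},
\end{equation}
where
\[
\mathfrak m(\phi)=-\frac1\kappa\int\big((1-\kappa)\xi'-\xi W'\big)\rho\,dx,\qquad
\Omega_\xi=X^{\otimes2}(\xi[\cdot,\cdot])+\frac1\kappa X\big((1-\kappa)\xi'-\xi W'\big).
\]
By linearity, \eqref{2.10} can be applied to one variable of any kernel.

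Note that $N^{-1}\xi\cdot\nabla X(\psi)=\int\xi\psi'\rho\,dx+N^{-1}X(\xi\psi')$, and recall \eqref{2.2}. Each term on the right of \eqref{2.10} therefore either has lower degree in $X$ than the left side, or carries a factor $1/N$ and has degree at most one higher. Starting from degree $p$, a term which has acquired $j$ such factors is $O(N^{k-j}(N\log N)^{(p+j)/2})$. Iteration thus expresses $\av{f\Theta}$ as $\Phi_c$ composed with a power series in $1/N$ over $\cA$. The scalar part of this series is the expansion of $\av\Theta$. At leading order each factor $X(\phi)$ is either replaced by $\mathfrak m(\phi)+\gamma_E(\phi)\partial$, or is contracted with another factor $X(\psi)$ to give
\[
\mathcal C(\phi,\psi)=\int\gamma_x(\phi)\psi'(x)\,dx .
\]

Taking $f=1$ shows that $\mathfrak m$ and $\mathcal C$ are the limiting mean and covariance of $X$. In particular $\mathcal C$ is symmetric. An integration by parts now gives
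\begin{equation}\label{2.11}
\lim_{N\to\infty}\av{X(\phi)}=\mathfrak m(\phi)=-\mathcal C\big(\phi,W+(1-\kappa)\log\rho\big)=-\int v\phi'\,dx .
\end{equation}
The logarithmic singularities at $x_\pm$ are handled by integrating \eqref{2.7} over $z$. This also shows that $v$ is bounded and $v'$ is integrable.

Now take $\xi=\xi_{\partial_\theta V}$. By \eqref{2.6}, $\xi\rho=-\partial_\theta u$. Hence $\xi(x_\pm)=0$, the point $E$ moves with velocity $\xi(E)$, and $\partial_\theta f=-\xi\cdot\nabla f$. Using \eqref{2.10} once, we find
\[
\partial_\theta\av f=\av{\partial_\theta f}-{\rm Cov}\big(f,\kappa NX(\partial_\theta V)+X(\partial_\theta W)\big)={\rm Cov}\big(f,\kappa\Omega_\xi-X(\partial_\theta W)\big).
\]
So Proposition \ref{P2.1} applies, with
\begin{align*}
\mu_\theta&=h(E)\,\partial+\kappa\,\gamma_E^{\otimes2}(\xi[\cdot,\cdot])\,\partial^2,\\
h(x)&=2\kappa(\mathfrak m\otimes\gamma_x)(\xi[\cdot,\cdot])+\gamma_x\big((1-\kappa)\xi'-\xi W'-\partial_\theta W\big).
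\end{align*}

It remains to recognise both coefficients as total derivatives. The same calculation with $\sum_j\phi(x_j)$ in place of $f$ gives $\partial_\theta\mathfrak m(\phi)=\mathfrak m(\xi\phi')+\int h\phi'\,dx$. By \eqref{2.11} this says $h=-\partial_\theta v-\xi v'$, so $h(E)=-\frac d{d\theta}v(E)$. Next, for smooth $\xi$ vanishing at $x_\pm$,
\[
4\pi^2\kappa^2\,\gamma_E^{\otimes2}(\xi[\cdot,\cdot])=-\xi'(E)+\xi(E)\,d'(E)/d(E).
\]
To check this, let $\xi$ be $1/(z-x)$ minus its affine interpolant at $x_\pm$. Then $\xi[x,y]$ equals $(z-x)^{-1}(z-y)^{-1}$ up to a constant, and the identity follows from \eqref{2.7}. Such functions span a dense subspace. Finally, since $\partial_\theta\rho=-(\xi\rho)'$, the right side equals $\frac d{d\theta}\log(\rho d)(E)$.
\end{proof}

\section{Recurrences for the Jacobi ensemble}\label{S3}
Consider the weight $x^a(1-x)^b$ on $(0,1)$ with
\[
a+1=\kappa(l_0+\tfrac12),\qquad b+1=\kappa(l_1+\tfrac12),\qquad l_0,l_1\in\{0,1,\dots,N\}.
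\]
We label this ensemble $(N,l_0,l_1)$. We define $u$, and hence $\Phi_c$, using the equilibrium density of $V=-(l_0\log x+l_1\log(1-x))/N$, which is
\begin{equation}\label{3.1}
N\rho(x)=\frac{\sqrt{(2N+l_0+l_1)^2x(1-x)-l_0^2(1-x)-l_1^2x}}{2\pi x(1-x)}=\frac{(2N+l_0+l_1)R(x)}{2\pi x(1-x)}.
\end{equation}
The ensemble $(N,N,N)$ is regular one-cut. The \emph{successor} of $(N,l_0,l_1)$ is $(N,l_0,l_1-1)$ if $l_1\ge1$, and is $(N-1,l_0,1)$ if $l_1=0$.

\subsection{A differential equation}
For $0\le t<1$, let $\av\cdot_t$ be the average after the weight is multiplied by $(1-tx)^{-\kappa}$. As $t\to1$ it tends to the average for the successor. For $l_1\ge1$ this follows by dominated convergence.

For $l_1=0$ we have $b-\kappa<-1$, so the measure $x^a(1-x)^b(1-tx)^{-\kappa}dx$ of the largest eigenvalue concentrates at $1$ after normalisation. Near $1$, the weight of each other eigenvalue, including its interaction with the largest, is dominated by $(1-x)^{b+\kappa}$ and converges to it. The limit is thus the successor together with one eigenvalue at $1$, which the cutoff in $f$ removes.

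Introduce $\sigma=t(1-t)$, $\dd=\sigma\,d/dt$ and
\[
p_0=a+1-\kappa,\qquad p_1=b+1-\kappa,\qquad p_\infty=a+b+1+2\kappa(N-1).
\]

\begin{proposition}\label{P3.1}
Let $Z(t)=t^{p_\infty/2}(1-t)^{-p_1/2}\av{\prod_j(1-tx_j)^{-\kappa}}$ and $\Psi[f]=Z(t)\av f_t$. Then
\begin{equation}\label{3.2}
\dd^2\Psi[f]=\Psi[(Q+\sigma\cL)f],
\end{equation}
where
\[
4Q=p_\infty^2(1-t)+p_1^2t-(p_0^2-1)\sigma,\qquad\cL=\kappa\,\xi_t\cdot\nabla,\qquad\xi_t(x)=\frac{x(1-x)}{1-tx}.
\]
\end{proposition}

\begin{proof}
Put $U_p=\sum_j(x_j/(1-tx_j))^p$, $\alpha_1=\kappa N$ and $\alpha_2=\kappa N+p_0$. For the modified weight, \eqref{2.4} has
\[
\delta(\xi_t)=\frac{\alpha_1\alpha_2}\kappa-\sigma(\kappa U_1^2+U_2)-\big(p_\infty+1-(\alpha_1+\alpha_2+1)t\big)U_1 .
\]
The first two $t$-derivatives of $\prod_j(1-tx_j)^{-\kappa}$ produce the factors $\kappa U_1$ and $\kappa(\kappa U_1^2+U_2)$. So $J[f]=\av{f\prod_j(1-tx_j)^{-\kappa}}$ satisfies
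\[
\sigma J''[f]+\big(p_\infty+1-(\alpha_1+\alpha_2+1)t\big)J'[f]-\alpha_1\alpha_2J[f]=J[\cL f].
\]
Equation \eqref{3.2} is the self-adjoint form of this.
\end{proof}

\begin{remark}
For $f=1$ this is the hypergeometric equation for a Selberg correlation integral found by Kaneko \cite{Ka93}. For general $f$ it is a form of the null vector equation of \cite{BPZ84}.
\end{remark}

\subsection{Passing to the successor}

\begin{proposition}\label{P3.3}
Let $\Phi_c^*$ refer to the successor. Then
\begin{equation}\label{3.3}
\Phi_c\doteq\Phi_c^*\circ\Big(1+N^{-1}\mu+\sum_{j\ge2}N^{-j}S_j\Big),\qquad S_j\in\cA .
\end{equation}
For $l_1\ge1$ the coefficients are smooth functions of $c/N$ and of $(l_0/N,l_1/N)\in[0,1]^2$. For $l_1=0$ they are smooth functions of $c/N$ and $l_0/N$.
\end{proposition}

\begin{proof}
We construct an approximate solution of the equation adjoint to \eqref{3.2}, pair it with $\Psi$, and then examine the resulting operator.

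\smallskip\noindent\emph{The adjoint solution.}
We have $4Q\ge p_\infty^2(1-t)^2+p_1^2t$ and $|p_1|\ge\kappa/2$, so $Q$ is bounded below by a positive constant. In the variable $\log(t/(1-t))$, the operator $\dd$ is the derivative and $Z$ is the solution of $\dd^2Z=QZ$ which decays at $-\infty$. Let $\tilde Z$ be the solution which decays at $+\infty$, normalised by $\tilde Z\dd Z-Z\dd\tilde Z=1$. Both $\dd Z/Z$ and $-\tilde r:=-\dd\tilde Z/\tilde Z$ are at least $\sqrt{\min Q}$. Therefore $Z\tilde Z$ and $Z\dd\tilde Z$ are bounded, uniformly in all parameters. Also $\tilde r\to-\sqrt Q$ and $\dd\tilde r\to0$ at both ends.

Following Olver's treatment of turning points \cite{Ol74}, we use the ansatz $\tilde ZA+(\dd\tilde Z)B$. Here $A(t)$ and $B(t)$ are operators on $\cS$. A direct calculation gives
\begin{multline}\label{3.4}
(\dd^2-Q-\sigma\cL)\big(\tilde ZA+(\dd\tilde Z)B\big)\\
=\sigma\tilde Z\big[(\sigma A')'+Q'B+2QB'-\cL A\big]+\sigma\,\dd\tilde Z\,\big[2A'+(\sigma B')'-\cL B\big].
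\end{multline}
Write $Q=N^2q+\sigma/4$, and treat $p_0/N$, $|p_1|/N$, $p_\infty/N$ as independent parameters in $q$. By \eqref{3.1},
\[
q=\frac{\kappa^2(2N+l_0+l_1)^2}{4N^2}(1-tx_-)(1-tx_+)+O(1/N).
\]
So $q$ has a simple zero $t_*\ge1$ near $1/x_+$, it is positive on $[0,t_*)$, and $1-tE$ is bounded away from zero on $[0,t_*]$. On this interval \eqref{2.2} expands $\cL/N$ in powers of $1/N$, with leading term $\cL_0=\kappa(\xi_t\rho)(E)\partial$.

Put $A=\sum_jN^{-j}A_j$ and $B=\sum_jN^{-j-1}B_j$. The brackets in \eqref{3.4} vanish to all orders if
\[
q'B_j+2qB_j'-\cL_0A_j=F_j,\qquad2A_j'-\cL_0B_j=\tilde F_j,
\]
where $F_j,\tilde F_j$ are determined by the earlier terms and vanish for $j=0$. Equivalently, $C_j^\pm=A_j\pm\sqrt qB_j$ satisfy
\[
(C_j^\pm)'=\pm\frac{\cL_0C_j^\pm+F_j}{2\sqrt q}+\frac{\tilde F_j}2 .
\]
In the variable $\pm\sqrt{t_*-t}$ these two equations form a single equation with smooth coefficients. Its homogeneous solution is a real translation $e^{h\partial}$. Solve it with value $\delta_{j,0}$ at $t_*$ and take even and odd parts. This gives $A_j$ and $B_j$, smooth in $t\in[0,t_*]$ and in the parameters, including where $t_*=1$.

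\smallskip\noindent\emph{The pairing.}
Truncate $A$ and $B$, and let $y=\tilde Z\tilde Cg$ with $\tilde C=A+\tilde rB$. We identify a test function with its statistic $f$. By \eqref{3.2}, \eqref{3.4} and the bounds on $Z\tilde Z$ and $Z\dd\tilde Z$, the Wronskian
\[
(\dd\Psi)[y]-\Psi[\dd y]=\av{\tilde Cg}_t+Z\tilde Z\Big((\dd\av\cdot_t)[\tilde Cg]-\av{(\dd\tilde C)g}_t\Big)
\]
has $t$-derivative $O(N^{-m})$ on $(0,1)$. This estimate uses only the fact that $\av\cdot_t$ is a probability measure.

The last term tends to zero at both ends. Indeed $\dd\tilde C\to0$. Also, for fixed $N$ and $f$, the function $\av f_t$ converges, and $\dd^2\av f_t$ is bounded because $\sigma^pU_p\le N$. Hence $\dd\av f_t\to0$. Consequently
\begin{equation}\label{3.5}
\av{C(0)g}_0=\av{C(1)g}_1+O(N^{-m}),\qquad C(t)=A(t)-\sqrt{Q(t)}B(t)\quad(t=0,1).
\end{equation}
Both $C(0)$ and $C(1)$ are series in $1/N$ with a translation as leading term. Their coefficients are smooth up to $|p_1|/N=0$.

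\smallskip\noindent\emph{The form of the operator.}
When the parameter $|p_1|/N$ is positive, $q>0$ on $[0,1]$. Then $\dd r+r^2=Q$ has a formal solution $r=-N\sqrt q+\cdots$, equal to $-\sqrt Q$ at $t=0,1$. The vanishing of the brackets in \eqref{3.4} shows that the formal series $C=A+rB$ satisfies $2rC'+(\sigma C')'=\cL C$. Solving for $C'$ by iteration gives
\[
C'=\Big(-\frac{\cL}{2N\sqrt q}+N^{-1}\mu_t+O(N^{-2})\Big)C,
\]
with all coefficients in $\cA$. The first term is a vector field. Hence, apart from a factor of the form displayed in \eqref{3.3}, $C(1)C(0)^{-1}$ is the Taylor expansion of the substitution
\[
x_j\mapsto x_j-\frac{\eta(x_j)}N,\qquad\eta(x)=\int_0^1\frac{\kappa\,\xi_t(x)}{2\sqrt{q(t)}}\,dt .
\]
The coefficients of that factor lie in fixed finite-dimensional subspaces of $\cA$. They are smooth up to $|p_1|/N=0$, since those of $C(0)$ and $C(1)$ are.

Finally we change to the variables $s_j$ of the successor. For $x$ in the bulk, \eqref{3.1} shows that $Nu(x)$ is homogeneous of degree one in $(N,l_0,l_1)$. It is smooth up to $l_0=0$ and through $l_1=0$, and it has the same value at $(N-1,l_0,1)$ as at $(N,l_0,-1)$. In both cases, therefore, the successor has counting function $Nu-\partial(Nu)/\partial l_1+O(1/N)$, with a full expansion in $1/N$. By \eqref{2.6} and \eqref{2.7}, extended by continuity to $l_0l_1=0$,
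\[
\frac{\partial(Nu)}{\partial l_1}=\frac{R(x)}{2\pi}\int_1^\infty\frac{dz}{(z-x)\sqrt{(z-x_-)(z-x_+)}}=\eta(x)\rho(x)+O(1/N).
\]
The second equality is the substitution $z=1/t$. So the change of variables cancels the displacement $\eta/N$, up to a smooth displacement of order $N^{-2}$. By \eqref{2.2}, the latter contributes a multiple of $\partial/N$ and terms of higher order. Thus \eqref{3.5} gives \eqref{3.3}.
\end{proof}

\subsection{Solution of the recurrences}

\begin{proposition}\label{P3.4}
There are a continuous functional $\Lambda$ on $\cS$ with $\Lambda\circ e^\partial=\Lambda$, and real constants $b_1,b_2$ depending only on $\beta$, such that for every regular one-cut weight
\begin{equation}\label{3.6}
\Phi_c\doteq\Lambda\circ e^{-c\partial}\,e^{(b_1\partial+b_2\partial^2)\log N}\,T
\end{equation}
with $T$ admissible.
\end{proposition}

\begin{proof}
Proposition \ref{P2.2} reduces the claim to the ensemble $(N,N,N)$. Propositions \ref{P3.3} and \ref{P2.1} reduce it further to $(N,N,0)$, and then, after the reflection $x\mapsto1-x$, to $(N,0,0)$. Write $\Phi_{N,c}$ for the functional of this last ensemble.

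Two applications of Proposition \ref{P3.3} lead from $(N,0,0)$ to $(N-1,0,0)$. The reflection replaces $c$ by $N-c$. We obtain the two recurrences
\begin{equation}\label{3.7}
\Phi_{N,c}\doteq\Phi_{N-1,c}\circ S_+,\qquad\Phi_{N,c}\doteq\Phi_{N-1,c-1}\circ S_-,
\end{equation}
with $S_\pm$ as in \eqref{3.3}. Together they give $\Phi_{N,c}\doteq\Phi_{N-2,c-1}\circ S$, where $S=1+N^{-1}\mu_\lambda+\cdots$ is smooth in $\lambda=c/N-1/2$. This recurrence preserves $y=c-N/2$.

We look for a solution of $S\,\cW_N(\lambda)=\cW_{N-2}(\lambda N/(N-2))$ in the form
\[
\cW_N(\lambda)=\Big(1+\sum_{j\ge1}N^{-j}D_j(\lambda)\Big)\exp\Big(-\tfrac12\mu_0\log N-M_\lambda(\partial)\Big).
\]
Order $1/N$ requires $2\lambda\,\partial_\lambda M_\lambda=\mu_0-\mu_\lambda$, which has a smooth solution vanishing at $\lambda=0$. Order $N^{-j-1}$ requires that
\[
2(j+\lambda\partial_\lambda)D_j-[\mu_\lambda,D_j]
\]
equal an element of $\cA$ determined by the earlier terms. The commutator lowers the degree in $s$, and $j+\lambda\partial_\lambda$ has the inverse $F\mapsto\int_0^1t^{j-1}F(t\lambda)\,dt$. So there is a smooth solution $D_j\in\cA$.

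Every seminorm of $\cW_Ng$ is $O(N^C)$, where $C$ depends only on $K$ and $\beta$. Hence, for a suitable truncation, $\Phi_{N,N/2+y}[\cW_N(y/N)g]$ changes by $O(N^{-m})$ when $N$ increases by two. This is uniform in $y$ when $|y|/N$ is bounded away from $1/2$, a condition which persists as $N$ increases. So there is a limit $\Lambda^{\epsilon,y}[g]$ along integers $N$ of parity $\epsilon$. It is continuous in $g$ and does not depend on the truncation. Summing the increments gives
\begin{equation}\label{3.8}
\Phi_{N,N/2+y}\doteq\Lambda^{\epsilon,y}\circ\cW_N(y/N)^{-1},
\end{equation}
uniformly in $y$.

Now fix $y$ and insert \eqref{3.8} into \eqref{2.1} and \eqref{3.7}. Apply the resulting identities to $\cW_N(y/N)g$ and let $N\to\infty$. Conjugation by $e^{\frac12\mu_0\log N}$ multiplies the size of an element of $\cA$ by at most a power of $\log N$. So every term carrying a factor $1/N$ disappears in the limit. With $\epsilon'$ the opposite parity, we obtain
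\[
\Lambda^{\epsilon,y}=\Lambda^{\epsilon,0}\circ e^{-y\partial},\qquad\Lambda^{\epsilon,y}=\Lambda^{\epsilon',y+1/2}=\Lambda^{\epsilon',y-1/2}.
\]
Thus $\Lambda=\Lambda^{{\rm even},0}$ satisfies $\Lambda\circ e^\partial=\Lambda$, and $\Lambda^{\epsilon,c-N/2}=\Lambda\circ e^{-c\partial}$ for both parities. Equation \eqref{3.8} becomes \eqref{3.6}.
\end{proof}

The construction gives the same $\Lambda$ for all $K$, and the exponents $M$, $b_1$, $b_2$ do not depend on $k$. By periodicity we may set $\Lambda_n=\int_0^1e^{2\pi int}\Lambda\circ e^{t\partial}\,dt$. Then $\Lambda_n\circ\chi(\nu)=\chi(n)\Lambda_n$ for smooth $\chi$, and $\Lambda=\sum_{|n|\le K}\Lambda_n$ on $\cS$. The first of these identities extends $\Lambda_n$ to $C_c^\infty(\mathbb R^k)$. For $k=1$ it forces
\begin{equation}\label{3.9}
\Lambda_n[g]=a_n\int e^{2\pi ins}g(s)\,ds
\end{equation}
for constants $a_n=\overline{a_{-n}}$. We can now write \eqref{3.6} as
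\begin{equation}\label{3.10}
\Phi_c\doteq\sum_{|n|\le K}e^{2\pi in(c-\hat M_1)-4\pi^2n^2\hat M_2}\,\Lambda_n\circ\Big(1+\sum_{j\ge1}N^{-j}D_j\Big),\qquad\hat M_i=M_i+b_i\log N .
\end{equation}

We have $a_0=1$. To see this, take $k=1$ and $g$ with Fourier support in $(-1,1)$, so that $\Phi_c[g]=a_0\int g+O(1/N)$. Average against a smooth function of $c/N$, and use the convergence of the empirical measure to $\rho$.

\section{Exponents and amplitudes}\label{S4}
In this section $k=1$ and $w(x)=e^{-\kappa Nx^2/2}$. Put $\vartheta=\arcsin(E/2)$. From \eqref{1.4} and \eqref{2.7},
\[
d(E)=4-E^2=(2\pi\rho(E))^2,\qquad2\pi v(E)=(1-1/\kappa)\vartheta .
\]
We insert the characteristic polynomial $P(z)=\prod_j(z-x_j)$, and move $z$ from an eigenvalue to $\pm i\infty$. Comparing the two directions relates consecutive harmonics. The idea of deriving a shift relation from a null vector equation is familiar from Teschner's work on Liouville theory \cite{Te95}.

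\subsection{A differential equation}
Define
\[
\Pi(z)=\exp\Big(N\int\log(z-y)\rho(y)\,dy\Big),\qquad\frac{\Pi'}{\Pi}=NG,\qquad G(z)=\frac{z-\sqrt{z^2-4}}2 .
\]

\begin{proposition}\label{P4.1}
The random variable $\mathcal M=\sup_z|P(z)/\Pi(z)|$ satisfies $\av{\mathcal M}\le N^C$ for $N\ge2$.
\end{proposition}

\begin{proof}
By the maximum principle the supremum is attained on $[-2,2]$, where $|\Pi(x)|=e^{N(x^2/4-1/2)}$. The function $\log|\Pi|$ is $N$-Lipschitz. Cauchy's estimate then shows that $|P/\Pi|\ge\mathcal M/2$ on a subinterval of length $1/(CN)$. Let $\mathcal Z_n$ be the normalisation of \eqref{1.2} for $n$ eigenvalues and the present weight. Confining $p$ additional eigenvalues to the subinterval gives
\[
\mathcal Z_{N+p}/\mathcal Z_N\ge N^{-C}e^{-\kappa pN}\av{\mathcal M^{\beta p}}.
\]
Mehta's integral \cite[Ch.~4]{Fo10} gives
\[
\frac{\mathcal Z_{n+1}}{\mathcal Z_n}=\sqrt{2\pi}\,(\kappa N)^{-\kappa n-1/2}\,\frac{\Gamma(1+\kappa(n+1))}{\Gamma(1+\kappa)},
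\]
which is at most $N^Ce^{-\kappa N}$ for $N\le n<N+p$. Choose $p\ge1/\beta$.
\end{proof}

Let $\cU(\zeta,x)$ be the density in $x$ of $\av{\sum_j\delta(x-x_j)P(x+\zeta)}/\Pi(x+\zeta)$.

\begin{proposition}\label{P4.2}
With $z=x+\zeta$ and primes on $\cU$ denoting $\zeta$-derivatives,
\begin{equation}\label{4.1}
\cU''-N\sqrt{z^2-4}\;\cU'+NG'(z)\,\cU=\frac1\kappa(\partial_x-\partial_\zeta)\frac{\cU}{\zeta}.
\end{equation}
\end{proposition}

\begin{proof}
For $\xi(x)=1/(z-x)$ we have $\delta(\xi)P+\xi\cdot\nabla P=\kappa(P''-NzP'+N^2P)$. Apply \eqref{2.4} with $F=P(z)\sum_j\phi(x_j)$. This shows that $\Pi\,\cU$, as a function of $(z,x)$, satisfies
\[
(\partial_z^2-Nz\partial_z+N^2)(\Pi\,\cU)=\frac1\kappa\,\partial_x\frac{\Pi\,\cU}{z-x}.
\]
Now use $G^2-zG+1=0$ and change variables to $(\zeta,x)$.
\end{proof}

\subsection{The connection problem}
In this subsection an operator $O(\epsilon)$ is a differential operator in $\nu$ whose coefficients, with all their derivatives, are $O(\epsilon)$. In a relation $\doteq$ it may depend on the required accuracy $N^{-m}$. Such operators do not enlarge the Fourier support. Conjugating one by $N^{C\nu}$ costs only a power of $\log N$. For $\delta>0$, an operator $1+O(N^{-\delta})$ can be inverted to any accuracy by a finite Neumann series. We abbreviate $\rho=\rho(E)$ and $L=L(E)$.

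\begin{proposition}\label{P4.3}
There is $\delta>0$ such that, on functions in $\cS$ with Fourier support in $\nu>0$,
\begin{equation}\label{4.2}
\Phi_c\doteq-e^{2\pi i(c+v(E))}\;\Phi_c\circ e^{2\pi is}\,L^{-(2\nu-1)/\kappa}\Big(\frac{\Gamma(1+\nu/\kappa)}{\Gamma(1+(1-\nu)/\kappa)}+O(N^{-\delta/3})\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $\cU(\zeta)[g]$ for the integral of $\cU(\zeta,x)$ against $g(Nu(x)-c)$. By Proposition \ref{P4.1} it is $O(N^C)$, and it tends to $\Phi_c[g]$ as $\zeta\to\infty$. Pair \eqref{4.1} with $g$ and expand the coefficients about $x=E$. At leading order $z$ is replaced by $E+\zeta$ and $\partial_x$ by $2\pi iN\rho\,\nu$. Each further order carries a factor $s/N$. We match two regions at
\[
\zeta_0=\frac{iy_0}{2\pi N\rho},\qquad y_0=N^\delta .
\]

\smallskip\noindent\emph{The outer region.}
Let $\zeta$ lie in a sector about the positive imaginary axis, with $|\zeta|\ge|\zeta_0|/2$. Divide \eqref{4.1} by $N\sqrt{z^2-4}$, where now $z=E+\zeta$. This gives
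\begin{equation}\label{4.3}
\cU'(\zeta)=\cU(\zeta)\circ\frac{G'(z)-2\pi i\rho\,\nu/(\kappa\zeta)}{\sqrt{z^2-4}}+\text{remainder}.
\end{equation}
The remainder consists of $\cU''$, $(\cU/\zeta)'$ and the higher Taylor terms. Express the derivatives by Cauchy's formula on a circle of radius proportional to $|\zeta|$. The remainder is then an average over that circle of $\cU(\zeta')$ composed with operators of size
\[
\frac{|\zeta|^{-2}+|\zeta|^{-1}}{N(1+|\zeta|)}.
\]
The integral of this size along a ray from $|\zeta_0|/2$ to infinity is $O(N^{-\delta})$. The error from truncating the Taylor expansion is $O(N^{-m})$ times the same integrable function.

The leading part of \eqref{4.3} is solved by the Fourier multiplier
\[
F(\zeta)=(1-G^2)^{-1/2}\Big(\frac{1-\bar\omega G}{1-\omega G}\Big)^{-\nu/\kappa},\qquad G=G(E+\zeta),\quad\omega=G(E+i0)=-ie^{i\vartheta},
\]
and $F(\infty)=1$. The ratio $F(\zeta')/F(\zeta)$ is bounded on the circles used above. Integrating from infinity, we see that $\cU(\zeta)\circ F(\zeta)^{-1}$ equals $\Phi_c$ plus an average of the functionals $\cU(\zeta')\circ F(\zeta')^{-1}\circ O(N^{-\delta/2})$. Iterate this identity finitely many times, choosing the circles small enough to remain in the region. Bound the last term by Proposition \ref{P4.1}. The result is
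\begin{equation}\label{4.4}
\cU(\zeta_0)\doteq\Phi_c\circ\big(1+O(N^{-\delta/2})\big)\,(2\pi\rho e^{i\vartheta})^{-1/2}\Big(\frac{y_0}{Le^{i\vartheta}}\Big)^{-\nu/\kappa}.
\end{equation}
Here we evaluated $F(\zeta_0)$ using $1-\omega^2=2\pi\rho e^{i\vartheta}$ and $1-\bar\omega G(E+\zeta)=\zeta/(2\pi i\rho)+O(\zeta^2)$.

\smallskip\noindent\emph{The inner region.}
Put $\zeta=iy/(2\pi N\rho)$ with $0\le y\le y_0$. Since $P(x_j)=0$, we may write $\cU=y\,\cK(y)$ with $\cK$ regular at $0$. Continue $\Pi$ across the real axis. Proposition \ref{P4.1} and Cauchy's estimate then show that $\cK$ and $\cK'$ are $O(N^C)$. Equation \eqref{4.1} becomes a perturbed Kummer equation,
\begin{equation}\label{4.5}
y\cK''+(2+1/\kappa+y)\cK'+\cK\circ(1+\nu/\kappa)\doteq\cK\circ O(y_0^2/N)+\cK'\circ O(y_0^2/N).
\end{equation}

Consider the scalar equation $y\phi''+(p+y)\phi'+\alpha\phi=h$, with $p=2+1/\kappa$ and $\phi$ regular at $0$. It can be written $(y^pe^y\phi')'=y^{p-1}e^y(h-\alpha\phi)$, so
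\[
|\phi'(y)|\le\frac C{1+y}\sup_{[0,y]}(|h|+|\phi|).
\]
By Gr\"onwall's inequality, the map $(\phi(0),h)\mapsto(\phi,\phi')$ has norm $O(y_0^C)$ on $[0,y_0]$. This is locally uniform in $\alpha\in\mathbb C$, so it holds for the $\alpha$-derivatives with the same exponent. Choose $\delta$ so small that all the fixed powers of $y_0$ occurring here are below $N^{1/8}$. Then \eqref{4.5} can be solved by iteration, and the leading solution is $\cK(0)\circ{}_1F_1(1+\nu/\kappa;2+1/\kappa;-y)$. Its large $y$ asymptotics give, with $\cK_+=\cK(0)$,
\begin{equation}\label{4.6}
\cU(\zeta_0)\doteq\cK_+\circ y_0^{-\nu/\kappa}\Big(\frac{\Gamma(2+1/\kappa)}{\Gamma(1+(1-\nu)/\kappa)}+O(N^{-\delta/2})\Big).
\end{equation}

\smallskip\noindent\emph{Matching.}
Compare \eqref{4.4} and \eqref{4.6}. Complex conjugation gives the corresponding result in the lower half plane. Together,
\begin{equation}\label{4.7}
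\Phi_c\doteq\cK_\pm\circ(2\pi\rho e^{\pm i\vartheta})^{1/2}(Le^{\pm i\vartheta})^{\mp\nu/\kappa}\Big(\frac{\Gamma(2+1/\kappa)}{\Gamma(1+(1\mp\nu)/\kappa)}+O(N^{-2\delta/5})\Big),
\end{equation}
where
\[
\cK_\pm[g]=\pm\frac i{2\pi N\rho}\Big\langle\sum_jg(s_j)\frac{P'(x_j)}{\Pi(x_j\pm i0)}\Big\rangle .
\]
Since $\Pi(x-i0)/\Pi(x+i0)=e^{2\pi iNu(x)}$, we have exactly $\cK_+=-\cK_-\circ e^{2\pi i(c+s)}$. Multiplication by $e^{2\pi is}$ lowers $\nu$ by one. For $\nu>-1$ the gamma ratio in the lower-sign version of \eqref{4.7} does not vanish, so that relation can be solved for $\cK_-$. Substituting in the upper-sign version gives \eqref{4.2}.
\end{proof}

\begin{corollary}\label{C4.4}
The functional $\Lambda$ can be normalised so that, for every $k$ and every regular one-cut weight, the exponential factor in \eqref{3.10} equals $e^{2\pi in(c+v(E))}L(E)^{-n^2/\kappa}$. The constants $a_n$ in \eqref{3.9} are then given by \eqref{1.6}.
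\end{corollary}

\begin{proof}
Put $e_n=e^{-2\pi in\hat M_1-4\pi^2n^2\hat M_2}$. For $n\ge1$, choose $g$ with Fourier support in $(n-\frac12,n+\frac12)$ and $\int e^{2\pi ins}g\,ds=1$. Evaluate both sides of \eqref{4.2} on $g$ using \eqref{3.10}. This gives
\begin{equation}\label{4.8}
e_n\big(a_n+o(1)\big)=-e_{n-1}\,e^{2\pi iv(E)}L^{-(2n-1)/\kappa}\Big(\frac{a_{n-1}\,\Gamma(1+n/\kappa)}{\Gamma(1-(n-1)/\kappa)}+o(1)\Big).
\end{equation}
Take $n=1$, and recall that $e_0=a_0=1$. If $a_1$ were zero, then \eqref{3.9} and \eqref{3.10} would make $\Phi_c[g]$ smaller than every power of $N$, contradicting the right side. So $a_1\ne0$.

Letting $N\to\infty$ at fixed $E$ shows that $b_1=0$ and $b_2=1/(4\pi^2\kappa)$. It also shows that the continuous functions
\[
M_1+v(E),\qquad M_2-\frac{\log(2\pi\rho d)(E)}{4\pi^2\kappa}
\]
do not depend on $c/N$. By \eqref{2.8} they do not depend on the weight either. We absorb these two constants into $\Lambda$, which proves the first claim. Now \eqref{4.8} reads
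\[
a_n=-a_{n-1}\frac{\Gamma(1+n/\kappa)}{\Gamma(1-(n-1)/\kappa)},
\]
and \eqref{1.6} follows.
\end{proof}

\section{Pointwise expansions}\label{S5}
\subsection{High frequencies}
To remove the restriction on the Fourier support, we use a complex translation with a logarithmic profile, in the manner of McBryan and Spencer \cite{MS77}. Let $\chi$ be a smooth even function, supported in $[-K,K]$ and equal to one on $[-K/2,K/2]$.

\begin{proposition}\label{P5.1}
Fix a regular one-cut weight, $k$ and $m$. For $K$ large enough, $\Phi_c[(1-\chi(\nu))g]=O(N^{-m})$ for every $g\in C_c^\infty(\mathbb R^k)$. When $k=1$, the same holds with $g$ the Dirac delta.
\end{proposition}

\begin{proof}
Use the coordinate $t=u(x)-u(E)$. It has an analytic inverse $x(t)$ for $|t|\le2t_0$, with $t_0>0$ fixed. Let $\psi_0$ be a smooth bump function equal to one on $|t|\le t_0/2$ and supported in $|t|\le t_0$. Set
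\[
\psi(t)=\frac1J\sum_{p=1}^J\psi_0(2^pt),\qquad J=\lfloor\tfrac18\log_2N\rfloor .
\]
For $0\le\tau\le\log N$, move each eigenvalue in the support of $\psi$ to the complex point $x(t_j+i\tau\psi(t_j)/N)$. Let $Y_\tau$ be the ratio of the analytically continued PDF, including the Jacobian, to the original PDF. In $\log Y_\tau$ the terms of first order in $\tau$ are purely imaginary. Estimating the second order terms gives
\begin{equation}\label{5.1}
\log|Y_\tau|\le\frac{C\tau^2}{N^2}\Big(\sum_{i,j}\psi[t_i,t_j]^2+N\sum_j\psi(t_j)^2\Big).
\end{equation}
The right side is always $O(N^{1/4}\log^2N)$.

Apply (iii), and \eqref{2.9} with $\epsilon=N^{-1/3}$. Outside an event of exponentially small probability, the region $|t|\le2^{-p}t_0$ contains $O(2^{-p}N)$ eigenvalues for each $p\le J$. Split the eigenvalues into the corresponding dyadic shells. In shell $p$ we have $\psi\le C(1+p)/J$. For points in shells $p\le p'$ we have $|\psi[t,t']|\le C2^p(1+p'-p)/J$. So the bracket in \eqref{5.1} is $O(N^2/J)$ outside the exceptional event. It follows that
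\begin{equation}\label{5.2}
\av{|Y_\tau|}\le N^C,\qquad0\le\tau\le\log N,
\end{equation}
with $C$ independent of $K$.

Let $h$ be the part of $(1-\chi(\nu))g$ with $\nu<0$; the other part is treated by conjugation. Let $f_\tau$ be the statistic associated with $e^{i\tau\partial}h=e^{2\pi\tau\nu}h$. Integration by parts on the region of ordered eigenvalues gives
\[
\frac d{d\tau}\av{Y_\tau f_\tau}=\Big\langle Y_\tau\Big(\partial_\tau f_\tau-\sum_j\frac{i\psi(t_j)}{1+i\tau\psi'(t_j)/N}\,\frac{\partial f_\tau}{\partial s_j}\Big)\Big\rangle .
\]
A $k$-tuple lying where $\psi=1$ contributes zero. Every other tuple has some $|s_j|\ge N^{7/8}/C$. There $e^{i\tau\partial}h$ and its first derivatives are smaller than any power of $N$. By \eqref{5.2}, the derivative is $O(N^{-m-1})$. At $\tau=\log N$ we have $|f_\tau|=O(N^{k-\pi K})$. Therefore
\[
\Phi_c[h]=O(N^{C+k-\pi K})+O(N^{-m}),
\]
which proves the first claim.

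For the Dirac delta, apply the same argument to $e^{i\tau_0\partial}h$ with $0<\tau_0<1$. The decay for $|s|\ge1$ and the bound at $\tau=\log N$ are uniform in $\tau_0$. The two parts together have the Fourier multiplier $(1-\chi(\nu))e^{-2\pi\tau_0|\nu|}$. The second factor is convolution with the Poisson kernel, and $\rho_{(1)}$ is continuous at $E$. So we may let $\tau_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Take $c=Nu(x)$. Choose $K$ as in Proposition \ref{P5.1}, and also so large that $\chi(\nu)g\in\cS$ and $K^2/4\kappa\ge m$. Apply \eqref{3.10} and Corollary \ref{C4.4} to $\chi(\nu)g$. For $|n|<K/2$ we have $\Lambda_n[D_j\chi(\nu)g]=\Lambda_n[D_jg]$, because $D_j$ does not enlarge the Fourier support. The remaining harmonics are $O(N^{-m})$. This proves \eqref{1.7}.

In particular $\av f\to\Lambda_0[g]$. Since $|f|^2$ is a finite sum of statistics of the same type, $\av{|f|^2}$ is bounded. For the Gaussian weight, the scaled bulk point process converges in law to ${\rm Sine}_\beta$ \cite{VV09}. Uniform integrability now identifies $\Lambda_0$.

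For $k=1$ and $g$ the Dirac delta, $\Phi_c[g]=\rho_{(1)}(x)/(N\rho(x))$. Together with \eqref{3.9} this gives \eqref{1.5}, where $a_{n,0}=a_n$ and every $a_{n,j}$ contains the factor $a_n$. Finally, integrate \eqref{1.5} against $N\rho\,\phi$ with $\phi\in C_c^\infty(x_-,x_+)$. The terms with $n\neq0$ become negligible, and comparison with \eqref{2.11} gives $\rho\,a_{0,1}=v'$.
\end{proof}

\subsection{The symmetric Cauchy case}
Consider the weight $(1+x^2)^{-\beta(N-1)/2-1-\alpha}$ with $\alpha=\hat\alpha\beta N/2$ and $\hat\alpha>0$. Here $V=(1+\hat\alpha)\log(1+x^2)$ and $W=(1-\kappa)\log(1+x^2)$. The equilibrium density is \cite{FR21}
\[
\rho(x)=\frac{\hat\alpha\sqrt{x_+^2-x^2}}{\pi(1+x^2)},\qquad x_+=\frac{\sqrt{1+2\hat\alpha}}{\hat\alpha}.
\]
The terms $\log(1+x^2)$ cancel in the definition of $v$, so that
\[
2\pi v(x)=\Big(1-\frac2\beta\Big)\arcsin\frac x{x_+},\qquad L(x)=\frac{4N\hat\alpha\,(x_+^2-x^2)^{3/2}}{x_+(1+x^2)} .
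\]

\begin{corollary}
For the symmetric Cauchy weight, every $\beta>0$, and uniformly on compact subsets of $|x|<x_+$,
\begin{multline*}
\frac1N\rho_{(1)}(x)=\rho(x)+\frac{1-2/\beta}{2\pi N\sqrt{x_+^2-x^2}}
-\frac{2\,\Gamma(1+2/\beta)\rho(x)}{L(x)^{2/\beta}}\cos2\pi\big(Nu(x)+v(x)\big)\\
+O\big(N^{-\min(2,\,1+2/\beta,\,8/\beta)}\big).
\end{multline*}
\end{corollary}

\begin{remark}
1.~The second term is the bulk part of the smoothed correction computed in \cite{FR21} for $\beta=1,4$, and expected there to hold for general $\beta$. Pointwise, it is the leading correction for $\beta<2$. For $\beta\ge2$ the leading correction is the third term.\\
2.~For the Gaussian weight with $\beta=2$, Theorem \ref{T1} gives \eqref{1.1}. For even $\beta$, the amplitudes \eqref{1.6} and the phase $v$ agree with \cite{DF06}.\\
3.~We have not treated weights with hard edges or several cuts. For $k\ge2$, the expansion \eqref{1.7} is proved against smooth test functions on the microscopic scale, and the $\Lambda_n$ are specified by the limit in Proposition \ref{P3.4} and not in closed form.
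\end{remark}

\end{document}
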